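\documentclass[a4paper,11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\E{\mathcal E}
\def\A{\mathcal A}

\begin{document}

\title[Sobolev inequalities and the Kuramoto--Sivashinsky equation]
{Sobolev inequalities and extensive bounds\\ for the Kuramoto--Sivashinsky equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We prove two Sobolev-type inequalities for $L$-periodic solutions of
  the Kuramoto--Sivashinsky equation, by cutting the spectrum at a
  frequency adapted to each level set. They imply that the mean
  dissipation per unit length is bounded independently of $L$, and
  they remove the logarithms from the estimates of Otto and of
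  Goldman, Josien and Otto. We deduce that there is an absorbing ball
  of radius $O(L^{5/6})$ in $L^2$, and that the dimension of the
  global attractor is of exact order $L$.
\end{abstract}

\keywords{Kuramoto--Sivashinsky equation, extensivity, Sobolev
  inequality, spectral splitting, attractor dimension}

\subjclass[2020]{35B45, 35B41, 35K30, 37L30, 46E35.}

\maketitle

\section{Introduction and main results}
\label{sec:intro}

Let $\T=\R/L\Z$ be a circle of length $L\geq 1$, and let $V$ be the
space of real functions in $L^2(\T)$ with mean zero. The
Kuramoto--Sivashinsky equation
\begin{equation}
  \label{eq:KS}
  u_t+uu_x+u_{xx}+u_{xxxx}=0
\end{equation}
defines a semigroup $S(t)$ on $V$, whose orbits are continuous in $V$
and smooth for $t>0$. It has a compact global attractor $\A_L$, see
\cite{NST,Ilyashenko,CEES,Goodman,Temam}. For large $L$, simulations
show a chaotic dynamics which is \emph{extensive}: averages per unit
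length do not depend on $L$, and the dimension grows in proportion to
$L$ \cite{PPP,Manneville}. It has been an open problem since the
1980s to prove upper bounds of this order. According to Otto
\cite{Otto}, the space-time averages of any solution satisfy, for
large $L$,
\begin{equation}
  \label{eq:Otto}
  \bigl\langle (|\partial_x|^\alpha u)^2\bigr\rangle^{1/2}
  \leq C_\alpha \ln^{5/3}L \quad\mathrm{for}\quad 1/3<\alpha\leq 2\,.
\end{equation}
Goldman, Josien and Otto \cite{GJO} lowered the power of the
logarithm, and bounded the cubic moments of the increments of $u$ with
a similar loss. To our knowledge these are the best estimates
available. Through the trace formula they bound the dimension of
$\A_L$ by $L$ times a power of $\ln L$.

\smallskip

Our aim is to remove these logarithms. The main idea comes from
spectral theory. In \cite{Rumin09}, extending an argument of Chemin
and Xu \cite{Chemin-Xu}, Rumin derives Sobolev--Orlicz inequalities by
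splitting a function $f$ into low and high frequencies, \emph{at a
  cutoff that depends on the level set of $f$ being measured}. The low
part is too small to reach the level, so that the high part must do
so, and an integration over all levels recovers the energy of $f$
without loss. We apply this scheme to the slope $u_x$ in space-time.
Here the low part has no useful pointwise bound. It is controlled
instead by the Burgers term of \eqref{eq:KS}, which prevents a smooth
slope from staying large for long.

Given a solution $u$ and a cylinder $Q=\T\times[t_0,t_1]$ with
$0<t_0<t_1$, we set
\begin{equation}
  \label{eq:E}
  \E=\E_Q(u)=\iint_Q u_{xx}^2\,dx\,dt+\|u(t_0)\|_2^2+\|u(t_1)\|_2^2\,.
\end{equation}
We write $|Q|=L(t_1-t_0)$, $\langle f\rangle_Q=|Q|^{-1}\iint_Q f$ and
$D_hf(x)=f(x+h)-f(x)$. The letter $C$ always stands for a numerical
constant. In particular it depends neither on $L$, nor on $u$ or $Q$.

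\begin{thm}
  \label{thm:slope}
  Any solution of \eqref{eq:KS} satisfies, on any cylinder $Q$,
  \begin{equation}
    \label{eq:slope}
    \iint_Q|u_x|^{5/2}\,dx\,dt\leq C\,\E_Q(u)\,.
  \end{equation}
\end{thm}
The same scheme applies to increments.
\begin{thm}
  \label{thm:incr}
  Any solution of \eqref{eq:KS} satisfies, on any cylinder $Q$ and for
  all $h>0$,
  \begin{equation}
    \label{eq:incr}
    \iint_Q|D_hu|^3\,dx\,dt\leq C\,h\,\bigl(\E_Q(u)+|Q|\bigr)\,.
  \end{equation}
\end{thm}
The left sides are superquadratic in $u$, while $\E$ is quadratic.
Thus neither inequality holds for arbitrary functions. The exponents
are those given by the scaling $u\mapsto r^3u(rx,r^4t)$ of the
equation $u_t+uu_x+u_{xxxx}=0$, under which $\E$,
$\iint|u_x|^{5/2}$ and $h^{-1}\iint|D_hu|^3$ are all multiplied by
$r^5$.

\smallskip

In \eqref{eq:KS}, energy is produced at the rate $\int u_x^2$ and
dissipated at the rate $\int u_{xx}^2$. Since $5/2>2$, the inequality
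\eqref{eq:slope} shows that these two rates can balance only at a
bounded density. This leads to the following bounds, which do not
involve the initial data.
\begin{thm}
  \label{thm:ext}
  Let $u$ be a solution of \eqref{eq:KS} with $u(0)\in V$.

  $\bullet$ For all $t>0$ one has
  \begin{equation}
    \label{eq:ball}
    \|u(t)\|_2\leq C\bigl(L^{5/6}+L^{3/2}\,t^{-1}\bigr)\,.
  \end{equation}

  $\bullet$ If $t_0\geq L^{2/3}$ and $t_1-t_0\geq L^{2/3}$, then
  \begin{equation}
    \label{eq:ext}
    \bigl\langle u_x^2+u_{xx}^2+|u_x|^{5/2}\bigr\rangle_Q\leq C
    \quad\mathrm{and}\quad
    \bigl\langle|D_hu|^3\bigr\rangle_Q\leq Ch\quad\mathrm{for\ all}\ h>0\,.
  \end{equation}

  $\bullet$ On the same cylinders, with $C_\alpha$ depending only on
  $\alpha$,
  \begin{equation}
    \label{eq:frac}
    \bigl\langle(|\partial_x|^\alpha u)^2\bigr\rangle_Q\leq C_\alpha
    \quad\mathrm{for}\quad 1/3<\alpha\leq2\,.
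  \end{equation}
\end{thm}
Hence \eqref{eq:Otto} holds without logarithm in its whole range. As
for \eqref{eq:ball}, the radius of an absorbing ball was bounded by
$O(L^{5/2})$ for odd solutions in \cite{NST}, by $O(L^{8/5})$ in
\cite{CEES}, by $O(L^{3/2})$ in \cite{Bronski-Gambill} and by
$o(L^{3/2})$ in \cite{Giacomelli-Otto}. The results of \cite{Otto}
give $O(L^{5/6+\varepsilon})$ on average in time.

\medskip

A second use of spectral splitting, now for orthonormal families,
turns \eqref{eq:ext} into the extensivity of the attractor. We denote
by $\dim_H$ and $\dim_F$ the Hausdorff and fractal (upper box)
dimensions in $V$.
\begin{thm}
  \label{thm:dim}
  For all $L\geq1$ one has
  \begin{equation}
    \label{eq:dim}
    \frac L\pi-2\leq\dim_H\A_L\leq\dim_F\A_L\leq CL\,.
  \end{equation}
  Moreover, the sum of the first $n$ uniform Lyapunov exponents on
  $\A_L$ is at most $CL-n^5/(2L^4)$.
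\end{thm}
The lower bound is classical, and the new statement is the upper one.

Two related questions are not settled here. One expects
\eqref{eq:frac} to hold down to $\alpha=0$, see
\cite{Otto,Goluskin-Fantuzzi}, whereas we only obtain
$\langle u^2\rangle_Q\leq CL^{2/3}$. Nor do we prove that
$\dim_F\A_L/L$ has a limit.

\section{Proofs of main inequalities}
\label{sec:proofs}

We fix a solution $u$ and a cylinder $Q$, on which $u$ is smooth. We
put $g=u_x$ and write $\|\cdot\|_Q$ for the norm of $L^2(Q)$. Double
integrals are taken over $Q$, and $|\cdot|$ denotes the measure of
subsets of $Q$. Multiplying \eqref{eq:KS} by $u$ gives
\begin{equation}
  \label{eq:energy}
  \|u(t_1)\|_2^2+2\|g_x\|_Q^2=\|u(t_0)\|_2^2+2\|g\|_Q^2\,,
\end{equation}
so that
\begin{equation}
  \label{eq:gE}
  \|g_x\|_Q^2\leq\E\quad\mathrm{and}\quad\|g\|_Q^2\leq\E\,.
\end{equation}

To each level $\lambda\geq1$ of the slope we attach a length $\delta$
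and an amplitude $M$,
\begin{equation}
  \label{eq:scales}
  \delta=\lambda^{-1/4}\leq1\,,\quad M=\lambda\delta=\delta^{-3}\,,
  \quad\mathrm{so\ that}\quad
  \lambda^{1/2}=\delta^{-2}=\lambda\delta^2=M\delta\,.
\end{equation}
The measures $d\lambda/\lambda$, $d\delta/\delta$ and $dM/M$ are
proportional. Let $\chi\geq0$ be a fixed smooth even function of
integral one, supported in $[-1/2,1/2]$, and let
$\chi_r(y)=r^{-1}\chi(y/r)$. The low frequency part of a periodic
function $f$ is $\bar f=\chi_\delta*f$, the convolution being in $x$.
It depends on $\lambda$. We also use the local averages
\begin{displaymath}
  A_rf(x)=\frac1r\int_{|y|\leq r/2}|f(x-y)|\,dy\,,
\end{displaymath}
which satisfy, for all $r>0$,
\begin{equation}
  \label{eq:moll}
  |\partial_x^j(\chi_r*f)|\leq Cr^{-j}A_rf\quad\mathrm{for}\quad 0\leq j\leq4\,.
\end{equation}
The low frequency part of $u$ solves
\begin{equation}
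  \label{eq:low}
  \bar u_t+\bar u\bar u_x+\bar u_{xx}+\bar u_{xxxx}+\tau_x=0\,,
\end{equation}
where $\tau=B(u,u)$ and
$B(v,v')=\frac12(\overline{vv'}-\bar v\,\bar v')$.

We begin with two identities that express the effect of the Burgers
term on $\bar u$. They involve the functions
\begin{gather*}
  \varphi(s)=\frac s{\sqrt{1+s^2}}\,,\qquad
  \psi(s)=s\varphi(s)-s^2\varphi'(s)=\frac{s^4}{(1+s^2)^{3/2}}\,,\\
  \Theta(s)=\int_0^s\bigl(\varphi(\sigma)-\sigma\varphi'(\sigma)\bigr)d\sigma
  =\sqrt{1+s^2}+\frac1{\sqrt{1+s^2}}-2\,.
\end{gather*}
Both $\psi$ and $\Theta$ are even, vanish at $0$ and increase strictly
with $|s|$. The derivatives $\varphi',\varphi'',\varphi'''$ are
bounded, and
\begin{equation}
  \label{eq:phi}
  |\varphi(s)-s|\leq\min(|s|,|s|^3)\leq s^2\,,\qquad
  0\leq1-\varphi'(s)\leq\min(1,2s^2)\,.
\end{equation}

\begin{prop}
  \label{prop:id}
  $\bullet$ With $s=\bar g/\lambda$, one has
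  \begin{equation}
    \label{eq:id1}
    \lambda^2\iint\psi(s)
    =\Bigl[\lambda\int_\T(\varphi(s)-s)\,dx\Bigr]_{t_0}^{t_1}
    +\iint(\varphi'(s)-1)(\bar g_{xx}+\bar g_{xxxx}+\tau_{xx})\,.
  \end{equation}
  $\bullet$ With $w=D_h\bar u$, $\vartheta=D_h\tau$ and $s=w/M$, one
  has
  \begin{equation}
    \label{eq:id2}
    M^3\,\partial_h\iint\Theta(s)
    =\Bigl[M^2\int_\T(\varphi(s)-s)\,dx\Bigr]_{t_0}^{t_1}
    +M\iint\varphi'(s)(w_{xx}+w_{xxxx}+\vartheta_x)\,.
  \end{equation}
\end{prop}

\begin{proof}
  $\bullet$ Differentiating \eqref{eq:low} gives
  $\bar g_t+\bar u\bar g_x+\bar g^2+f=0$, with
  $f=\bar g_{xx}+\bar g_{xxxx}+\tau_{xx}$. Since
  $-\int\varphi'(s)\bar u\bar g_x=\lambda\int\bar g\varphi(s)$ by
  parts, we get
  \begin{displaymath}
    \frac d{dt}\,\lambda\int_\T\varphi(s)
    =\lambda^2\int_\T\psi(s)-\int_\T\varphi'(s)f\,.
  \end{displaymath}
  As $s$ and $f$ have mean zero, \eqref{eq:id1} follows by integration
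  in time.

  $\bullet$ One has $w_h=\bar g(x+h)$, hence $\bar g=w_h-w_x$ and
  $D_h(\bar u\bar u_x)=\bar uw_x+ww_h$. Therefore
  $w_t+\bar uw_x+ww_h+f=0$, where now
  $f=w_{xx}+w_{xxxx}+\vartheta_x$. Moreover
  \begin{displaymath}
    -M\int_\T\varphi'(s)\bar uw_x=M^2\int_\T\varphi(s)(w_h-w_x)
    =M^2\int_\T\varphi(s)w_h\,.
  \end{displaymath}
  It follows that
  \begin{displaymath}
    \frac d{dt}\,M^2\int_\T\varphi(s)
    =M^2\int_\T\bigl(\varphi(s)-s\varphi'(s)\bigr)w_h-M\int_\T\varphi'(s)f\,.
  \end{displaymath}
  The first term on the right is $M^3\partial_h\int\Theta(s)$, and $s$
  has mean zero again.
\end{proof}

The first identity is an integrated form of the classical Riccati
equation for the slope along characteristics. The second is a bounded
variant of the modified K\'arm\'an--Howarth--Monin identity of
\cite{GJO}, where $s|s|$ appears in place of $\varphi$; see also
\cite{Golse-Perthame}. The view of \eqref{eq:KS} at large amplitude as
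a perturbed Burgers equation goes back to \cite{Giacomelli-Otto}.

We next bound the commutator $\tau$, in the manner of \cite{CET}.
\begin{prop}
  \label{prop:comm}
  $\bullet$ For smooth $v,v'$ and $j=0,1,2$ one has
  \begin{equation}
    \label{eq:comm}
    |\partial_x^jB(v,v')|\leq C\delta^{2-j}A_\delta(v_x)\,A_\delta(v'_x)\,.
  \end{equation}
  $\bullet$ Given $K\geq1$, let $b=A_{2K\delta}\,g$ and
  $r=A_\delta(g-\chi_{K\delta}*g)$. Then, with $C$ independent of $K$,
  \begin{equation}
    \label{eq:tau}
    |\tau_{xx}|\leq C\bigl(K^{-2}b^2+br+r^2\bigr)\,.
  \end{equation}
\end{prop}

\begin{proof}
  $\bullet$ The form $B$ is unchanged when constants are added to $v$
  and $v'$. To estimate it at $x_0$ we may thus suppose that
  $v(x_0)=v'(x_0)=0$. Then $|v|\leq\delta A_\delta(v_x)(x_0)$ on the
  interval $|x-x_0|\leq\delta/2$, and similarly for $v'$. Now
  \eqref{eq:comm} follows from \eqref{eq:moll} and the Leibniz rule.

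  $\bullet$ Let $v=\chi_{K\delta}*u$. By \eqref{eq:moll} one has
  $A_\delta(\partial_x^jv_x)\leq C(K\delta)^{-j}b$ for $j=0,1,2$.
  Hence \eqref{eq:comm}, used with $j=0$, gives
  \begin{displaymath}
    |\partial_x^2B(v,v)|=2\,|B(v_x,v_x)+B(v,v_{xx})|\leq CK^{-2}b^2\,.
  \end{displaymath}
  The remaining part of $\tau$ is $2B(v,u-v)+B(u-v,u-v)$, to which we
  apply \eqref{eq:comm} with $j=2$.
\end{proof}

Errors at level $\lambda$ will be measured by
\begin{displaymath}
  k(y)=\frac{|y|}{\lambda+|y|}\,,\qquad
  \Psi_\lambda(y)=\lambda^{1/2}k(y)\,y^2\,,\qquad
  N(\lambda)=\iint\Psi_\lambda(g)\,.
\end{displaymath}
Note that $k(y)\leq\min(1,|y|/\lambda)\leq2k(y)$. The function
$\Psi_\lambda$ is even and convex, because
$y^3/(1+y)=y^2-y+1-1/(1+y)$ is convex for $y\geq0$. It satisfies
$\Psi_\lambda(2y)\leq8\Psi_\lambda(y)$ and, by monotonicity,
\begin{equation}
  \label{eq:Young}
  \lambda^{1/2}k(y)\,z^2\leq\Psi_\lambda(y)+\Psi_\lambda(z)\,.
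\end{equation}
By Jensen's inequality, for any $r>0$,
\begin{equation}
  \label{eq:Jensen}
  \iint\Psi_\lambda(\bar g)\leq N(\lambda)
  \quad\mathrm{and}\quad
  \iint\Psi_\lambda(A_rg)\leq N(\lambda)\,.
\end{equation}
Finally
$\int_0^\infty\Psi_\lambda(y)\,d\lambda/\lambda=\pi|y|^{5/2}$, whence
\begin{equation}
  \label{eq:NS}
  \int_1^\infty N(\lambda)\frac{d\lambda}\lambda\leq\pi\Sigma\,,
  \quad\mathrm{where}\quad\Sigma=\iint|g|^{5/2}<\infty\,.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:slope}}
\label{sec:proof-slope}

Let $m(\lambda)=\bigl|\{|g|>\lambda\}\bigr|$ and $s=\bar g/\lambda$.
At a point where $|g|>\lambda$, either $|s|>1/2$ or
$|g-\bar g|>\lambda/2$. Therefore
\begin{equation}
  \label{eq:split}
  \lambda^{5/2}m(\lambda)\leq C\lambda^{5/2}\iint\psi(s)
  +4\delta^{-2}\|g-\bar g\|_Q^2\,.
\end{equation}
Let $K\geq1$, to be chosen below, and define $R(\lambda)\geq0$ by
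\begin{align*}
  R(\lambda)^2={}&\delta^2\|\bar u_x(t_0)\|_2^2+\delta^2\|\bar u_x(t_1)\|_2^2
  +\delta^2\|\bar g_{xx}\|_Q^2+\delta^6\|\bar g_{xxxx}\|_Q^2\\
  &+\delta^{-2}\|g-\bar g\|_Q^2+\delta^{-2}\|g-\chi_{K\delta}*g\|_Q^2\,.
\end{align*}
The Fourier transform $\hat\chi$ decays rapidly, and
$|1-\hat\chi(\eta)|\leq C\min(1,\eta^2)$. Hence
\begin{equation}
  \label{eq:LP}
  \int_0^\infty\eta^{i}\,|\hat\chi(\eta)|^2\frac{d\eta}\eta<\infty
  \ \ (i=2,6)\,,\qquad
  \int_0^\infty\frac{|1-\hat\chi(\eta)|^2}{\eta^{j}}\frac{d\eta}\eta<\infty
  \ \ (j=2,3)\,.
\end{equation}
We expand in Fourier series and put $\eta=\delta|\xi|$, or
$\eta=K\delta|\xi|$ in the last term of $R^2$. This gives
\begin{equation}
  \label{eq:R}
  \int_1^\infty R(\lambda)^2\frac{d\lambda}\lambda\leq CK^2\E\,.
\end{equation}

We now multiply \eqref{eq:id1} by $\lambda^{1/2}$ and estimate its
right side. By \eqref{eq:phi}, each boundary term is at most
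$\lambda^{-1/2}\|\bar g(t_i)\|_2^2=\delta^2\|\bar u_x(t_i)\|_2^2\leq
R^2$, and $|\varphi'(s)-1|\leq Ck(\bar g)^2$.

For the linear terms, we use
$k(y)^4\leq k(y)y^2/\lambda^2=\lambda^{-5/2}\Psi_\lambda(y)$. With
\eqref{eq:Jensen} and $\delta\leq1$ this gives
\begin{displaymath}
  \lambda^{1/2}\iint k(\bar g)^2|\bar g_{xx}+\bar g_{xxxx}|
  \leq N^{1/2}\,\delta^3\|\bar g_{xx}+\bar g_{xxxx}\|_Q\leq2N^{1/2}R\,.
\end{displaymath}
For the commutator, \eqref{eq:Young} and \eqref{eq:Jensen} give
$\lambda^{1/2}\|k(\bar g)b\|_Q^2\leq2N$, while
$\lambda^{1/2}\|r\|_Q^2\leq R^2$. Hence, by \eqref{eq:tau},
\begin{displaymath}
  \lambda^{1/2}\iint k(\bar g)^2|\tau_{xx}|
  \leq C\bigl(K^{-2}N+N^{1/2}R+R^2\bigr)\,.
\end{displaymath}
Since $2N^{1/2}R\leq K^{-2}N+K^2R^2$, the inequality \eqref{eq:split}
becomes
\begin{equation}
  \label{eq:level}
  \lambda^{5/2}m(\lambda)\leq C\bigl(K^{-2}N(\lambda)+K^2R(\lambda)^2\bigr)
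  \quad\mathrm{for}\quad\lambda\geq1\,.
\end{equation}

It remains to integrate over the levels. Those below $1$ contribute
$\int_0^1\lambda^{3/2}m(\lambda)\,d\lambda\leq\|g\|_Q^2\leq\E$. Thus
\eqref{eq:level}, \eqref{eq:NS} and \eqref{eq:R} yield
\begin{displaymath}
  \Sigma=\frac52\int_0^\infty\lambda^{3/2}m(\lambda)\,d\lambda
  \leq C\bigl(K^{-2}\Sigma+K^4\E\bigr)\,,
\end{displaymath}
with $C$ independent of $K$. We choose $K$ so that $CK^{-2}\leq1/2$.
As $\Sigma$ is finite, this proves Theorem~\ref{thm:slope}.

\subsection{Proof of Theorem~\ref{thm:incr}}
\label{sec:proof-incr}

We now measure the set $\{|D_hu|>M\}$ for $M\geq1$, with $\lambda$ and
$\delta$ tied to $M$ by \eqref{eq:scales}. Let $w$, $\vartheta$ and
$s=w/M$ be as in \eqref{eq:id2}, and put
\begin{displaymath}
  \sigma=D_hu/M\,,\qquad a(x)=A_\delta g(x)+A_\delta g(x+h)\,.
\end{displaymath}
From \eqref{eq:moll}, \eqref{eq:comm} and
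$|u-\bar u|\leq\delta A_\delta g$, we get
\begin{equation}
  \label{eq:point}
  \begin{gathered}
    |w_x|+\delta|w_{xx}|+\delta^2|w_{xxx}|\leq Ca\,,\\
    |\vartheta|+\delta|\vartheta_x|\leq C\delta^2a^2\,,\qquad
    |s-\sigma|\leq a/\lambda\,.
  \end{gathered}
\end{equation}
Also $\iint\Psi_\lambda(a)\leq CN(\lambda)$ by \eqref{eq:Jensen}. We
estimate the three space-time terms of \eqref{eq:id2} by means of
$N(\lambda)$ and of
\begin{displaymath}
  J=\iint|\varphi''(s)|\,(w_x^2+w_{xx}^2)\,.
\end{displaymath}

\smallskip - The first term is
$M\iint\varphi'(s)w_{xx}=-\iint\varphi''(s)w_x^2$, which is at most
$J$ in absolute value.

\smallskip - In the second one we truncate the slope at level
$\lambda$. Let $p=\lambda\varphi(w_x/\lambda)$. By \eqref{eq:phi} and
\eqref{eq:point},
\begin{displaymath}
  |p|\leq C\lambda k(a)\,,\qquad|p_x|\leq|w_{xx}|\,,\qquad
  |w_x-p|\leq Ck(a)\,a\,.
\end{displaymath}
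We integrate by parts once, and a second time in the part containing
$p$:
\begin{align*}
  M\iint\varphi'(s)w_{xxxx}={}&-\iint\varphi''(s)(w_x-p)\,w_{xxx}
  +\iint\varphi''(s)\,p_xw_{xx}\\
  &+M^{-1}\iint\varphi'''(s)\,w_x\,p\,w_{xx}\,.
\end{align*}
The middle integral is bounded by $J$. Since $M=\lambda\delta$, the
other two terms have integrands bounded by
$C\delta^{-2}k(a)a^2=C\Psi_\lambda(a)$.

\smallskip - In the third one we truncate the commutator. Let
$q=M^2\varphi(\vartheta/M^2)$. Since
$|\vartheta|/M^2\leq Ca^2/\lambda^2$, one has
\begin{displaymath}
  |q|\leq C\delta^2\min(a^2,\lambda^2)\leq C\lambda\delta^2k(a)\,a\,,\qquad
  |\vartheta_x-q_x|=\bigl(1-\varphi'(\vartheta/M^2)\bigr)|\vartheta_x|
  \leq C\delta\,k(a)\,a^2\,.
\end{displaymath}
Then in
\begin{displaymath}
  M\iint\varphi'(s)\vartheta_x=-\iint\varphi''(s)\,w_x\,q
  +M\iint\varphi'(s)(\vartheta_x-q_x)
\end{displaymath}
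both terms have integrands bounded by $C\Psi_\lambda(a)$, by
\eqref{eq:scales}.

\smallskip

To bound $J$ and the boundary terms we use the maximal function
$f^*=\sup_{0<r\leq1}A_rf$. It satisfies $\|f^*\|_2\leq C\|f\|_2$
uniformly in $L\geq1$, by the Hardy--Littlewood theorem applied to
three periods of $f$. Let $f^\dagger(x)=f^*(x)+f^*(x+h)$, and set
\begin{displaymath}
  G=g^\dagger+(g_x)^\dagger\,,\qquad U_i=u(t_i)^\dagger\quad(i=0,1)\,.
\end{displaymath}
These functions do not depend on $M$, and
$\|G\|_Q^2+\|U_0\|_2^2+\|U_1\|_2^2\leq C\E$ by \eqref{eq:gE}. From
\eqref{eq:moll} one has $|w_x|+|w_{xx}|\leq CG$ and
$|w(t_i)|\leq CU_i$. As $\varphi''$ is bounded and Lipschitz,
\eqref{eq:point} gives $|\varphi''(s)|\leq|\varphi''(\sigma)|+Ck(a)$,
and also $w_x^2+w_{xx}^2\leq C\delta^{-2}a^2$. Consequently
\begin{displaymath}
  J\leq C\iint|\varphi''(\sigma)|\,G^2+CN(\lambda)\,.
\end{displaymath}
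Using \eqref{eq:phi} in the boundary terms, we arrive at
\begin{displaymath}
  M^3\Bigl|\partial_h\iint\Theta(s)\Bigr|
  \leq CN(\lambda)+C\iint\Bigl|\varphi''\Bigl(\frac{D_hu}M\Bigr)\Bigr|\,G^2
  +C\sum_{i=0,1}\int_\T\min\Bigl(MU_i,\frac{U_i^3}M\Bigr)dx\,.
\end{displaymath}

We integrate this against $dM/M$. For any real $y$ and any $U\geq0$,
\begin{displaymath}
  \int_0^\infty|\varphi''(y/M)|\frac{dM}M\leq2\,,\qquad
  \int_0^\infty\min\Bigl(MU,\frac{U^3}M\Bigr)\frac{dM}M=2U^2\,.
\end{displaymath}
With \eqref{eq:NS} and Theorem~\ref{thm:slope}, the result is at most
$C\E$, uniformly in $h$. Since $\Theta(s)=0$ at $h=0$, an integration
in $h$ now gives
\begin{equation}
  \label{eq:lowincr}
  \int_1^\infty M^3\,\bigl|\{|D_h\bar u|>M/2\}\bigr|\,\frac{dM}M\leq Ch\E\,.
\end{equation}

For the high frequencies, Chebyshev's inequality gives
\begin{displaymath}
  M^3\,\bigl|\{|D_h(u-\bar u)|>M/2\}\bigr|\leq4\delta^{-3}\|D_h(u-\bar u)\|_Q^2\,.
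\end{displaymath}
From $|e^{ih\xi}-1|^2\leq2h|\xi|$ and the case $j=3$ of \eqref{eq:LP},
the integral of the right side against $dM/M$ is at most
$Ch\|u_{xx}\|_Q^2$. Together with \eqref{eq:lowincr} this shows that
\begin{displaymath}
  \int_1^\infty M^2\,\bigl|\{|D_hu|>M\}\bigr|\,dM\leq Ch\E\,.
\end{displaymath}
The same integral over $0<M<1$ is at most $|Q|\leq h|Q|$ if $h\geq1$,
and at most $\|D_hu\|_Q^2\leq h^2\|g\|_Q^2\leq h\E$ if $h\leq1$. Their
sum is $\frac13\iint|D_hu|^3$, and Theorem~\ref{thm:incr} follows.

\begin{rem}
  Both proofs rely on the dependence of $\delta$ on $\lambda$. The
  scale $\lambda^{-1/4}$ is the one at which the Riccati rate
  $\lambda$ meets the damping rate $\delta^{-4}$. With this choice,
  each error is summable over the levels by itself, either by
  orthogonality in frequency as in \eqref{eq:R}, or pointwise as in
  \eqref{eq:NS}. One never has to count the scales between $1$ and
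  $L$, and this is why no logarithm appears.
\end{rem}

\section{From Sobolev inequalities to extensive bounds}
\label{sec:bounds}

We prove Theorem~\ref{thm:ext} in this section. We write $T=t_1-t_0$,
and $e(t)=\|u(t)\|_2^2/L$ for the energy per unit length.

\subsection{Production versus dissipation}
\label{sec:balance}

Theorem~\ref{thm:slope} alone already closes the energy estimate.
\begin{prop}
  \label{prop:closed}
  On any cylinder $Q$ one has
  $\E_Q(u)\leq4\|u(t_0)\|_2^2+C|Q|$. In particular
  \begin{equation}
    \label{eq:closed}
    e(t_1)\leq4e(t_0)+CT\quad\mathrm{and}\quad
    \frac{\E_Q(u)}{|Q|}\leq C\Bigl(1+\frac{e(t_0)}T\Bigr)\,.
  \end{equation}
\end{prop}
\begin{proof}
  By \eqref{eq:energy}, $\E\leq2\|u(t_0)\|_2^2+2\|g\|_Q^2$. By
  H\"older's inequality, \eqref{eq:slope} and Young's inequality,
  \begin{displaymath}
    2\|g\|_Q^2\leq C\E^{4/5}|Q|^{1/5}\leq\tfrac12\E+C|Q|\,.\qedhere
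  \end{displaymath}
\end{proof}
Letting $t_1\to\infty$, we see that the long time average of
$u_x^2+u_{xx}^2$ is bounded by a numerical constant.

\subsection{From time averages to fixed times}
\label{sec:ball}

Since $u$ has mean zero, $u=-L^{-1}\int_0^LD_hu\,dh$. Hence
Theorem~\ref{thm:incr} and \eqref{eq:closed} give
\begin{displaymath}
  \langle u^2\rangle_Q\leq\langle|u|^3\rangle_Q^{2/3}
  \leq CL^{2/3}\Bigl(1+\frac{e(t_0)}T\Bigr)^{2/3}\,.
\end{displaymath}
The same bound then holds for $e(t')$ at some $t'\in[t_0,t_1]$. We
apply the first inequality of \eqref{eq:closed} between $t'$ and
$t_1$, and then Young's inequality, to obtain
\begin{equation}
  \label{eq:step}
  e(t_1)\leq C\Bigl(L^{2/3}+T+e(t_0)^{2/3}\frac{L^{2/3}}{T^{2/3}}\Bigr)
  \leq\frac18\,e(t_0)+C\Bigl(L^{2/3}+T+\frac{L^2}{T^2}\Bigr)\,.
\end{equation}
Given $t>0$, let $\theta=\min(t,L^{2/3})$ and
$s_j=t-\theta+2^{-j}\theta$ for $j\geq0$. On $[s_{j+1},s_j]$, the
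inequality \eqref{eq:step} reads
\begin{displaymath}
  e(s_j)\leq\frac18\,e(s_{j+1})+C\bigl(L^{2/3}+4^jL^2\theta^{-2}\bigr)\,.
\end{displaymath}
As $e$ is bounded on $[0,t]$, we can iterate this indefinitely from
$s_0=t$. We get
\begin{displaymath}
  e(t)\leq C(L^{2/3}+L^2\theta^{-2})\leq C(L^{2/3}+L^2t^{-2})\,,
\end{displaymath}
which is \eqref{eq:ball}.

\subsection{From increments to fractional derivatives}
\label{sec:frac}

Suppose that $t_0$ and $T$ are at least $L^{2/3}$. Then
$e(t_0)\leq CL^{2/3}\leq CT$, so that $\E\leq C|Q|$ by
\eqref{eq:closed}. Thus \eqref{eq:ext} follows from \eqref{eq:gE} and
Theorems~\ref{thm:slope} and~\ref{thm:incr}. It implies in turn that
$\langle|D_hu|^2\rangle_Q\leq C\min(h^2,h^{2/3})$. For $0<\alpha<1$,
Parseval's formula gives
\begin{displaymath}
  \bigl\langle(|\partial_x|^\alpha u)^2\bigr\rangle_Q
  =c_\alpha\int_0^\infty\langle|D_hu|^2\rangle_Q\,\frac{dh}{h^{1+2\alpha}}\,,
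\end{displaymath}
where $c_\alpha$ does not depend on $L$. This proves \eqref{eq:frac}
for $1/3<\alpha<1$. For $1\leq\alpha\leq2$ one uses
$|\xi|^{2\alpha}\leq\xi^2+\xi^4$. The proof of Theorem~\ref{thm:ext}
is complete.

\section{Ultracontractive norms and traces}
\label{sec:traces}

We turn to the linearization of \eqref{eq:KS} along a solution $u$,
which is $v_t=\mathcal L_uv$ with
\begin{displaymath}
  \mathcal L_uv=-v_{xxxx}-v_{xx}-(uv)_x\,.
\end{displaymath}
The growth of $n$-dimensional volumes is governed by the traces of
$\mathcal L_u$ on $n$-dimensional subspaces of $V$. Following an idea
of Ruelle \cite{Ruelle}, such traces are estimated by Lieb--Thirring
inequalities; see \cite{Temam,IKZ} for accounts. The inequality we
need is known. We include its short proof by spectral splitting, due
to Rumin \cite{Rumin11}, since it shows that the constant does not
depend on $L$.

\begin{prop}
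  \label{prop:trace}
  Let $v_1,\dots,v_n\in V\cap H^4(\T)$ be orthonormal in $L^2$, and let
  $\rho=\sum_jv_j^2$.

  $\bullet$ One has
  \begin{equation}
    \label{eq:LT}
    \sum_j\|v_j''\|_2^2\geq\frac{\pi^4}{45}\int_\T\rho^5\geq2\int_\T\rho^5\,.
  \end{equation}
  $\bullet$ For any smooth $u$ one has
  \begin{equation}
    \label{eq:trace}
    \sum_j\langle\mathcal L_uv_j,v_j\rangle
    \leq-\frac{n^5}{2L^4}+\int_\T(1+u_x^2)\,dx\,.
  \end{equation}
\end{prop}

\begin{proof}
  $\bullet$ Let $\Pi_\mu$ be the spectral projector of $\partial_x^4$
  on $]0,\mu]$, and let $\Pi_{>\mu}=1-\Pi_\mu$ on $V$. Counting the
  frequencies $\xi\in(2\pi/L)\Z$ with $0<\xi^4\leq\mu$, one finds
  \begin{displaymath}
    F(\mu)=\|\Pi_\mu\|_{1,\infty}
    =\frac2L\Bigl\lfloor\frac{L\mu^{1/4}}{2\pi}\Bigr\rfloor
    \leq\frac{\mu^{1/4}}\pi\,.
  \end{displaymath}
  This is also the value of the kernel of $\Pi_\mu$ on the diagonal.
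  Bessel's inequality thus gives $\sum_j|\Pi_\mu v_j(x)|^2\leq F(\mu)$.
  By the triangle inequality in $\R^n$,
  \begin{displaymath}
    \sum_j|\Pi_{>\mu}v_j(x)|^2\geq
    \bigl(\rho(x)^{1/2}-\pi^{-1/2}\mu^{1/8}\bigr)_+^2\,.
  \end{displaymath}
  We integrate in $x$ and $\mu$. The left side gives
  $\sum_j\|v_j''\|_2^2$. With $\mu=(\pi\rho)^4y^8$, the right side
  gives $\pi^4\int\rho^5$ times $\int_0^18y^7(1-y)^2dy=1/45$.

  $\bullet$ By parts,
  \begin{displaymath}
    \langle\mathcal L_uv,v\rangle=-\|v''\|_2^2+\|v'\|_2^2-\frac12\int_\T u_xv^2
    \leq-\frac12\|v''\|_2^2+\frac12\int_\T(1+|u_x|)\,v^2\,.
  \end{displaymath}
  We sum over the $v_j$, and use \eqref{eq:LT} and the inequality
  $y\rho\leq\rho^5+y^{5/4}$ for $y\geq0$. The trace is then at most
  \begin{displaymath}
    -\frac12\int_\T\rho^5+\frac12\int_\T(1+|u_x|)^{5/4}\,.
  \end{displaymath}
  Finally $\int\rho^5\geq n^5/L^4$ by H\"older's inequality, and
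  $(1+|u_x|)^{5/4}\leq2(1+u_x^2)$.
\end{proof}

\section{Dissipation and dimension}
\label{sec:dimension}

Equation \eqref{eq:KS} is semilinear parabolic with a quadratic
nonlinearity. Its semigroup $S(t)$ is therefore smooth on $V$
\cite[Ch.~3]{Henry}, and in particular uniformly differentiable on the
compact invariant set $\A_L$. Let
\begin{displaymath}
  q_n=\limsup_{T\to\infty}\ \sup_{u_0\in\A_L}\ \frac1T\int_0^T
  \sup_{v_1,\dots,v_n}\ \sum_{j=1}^n
  \langle\mathcal L_{S(t)u_0}v_j,v_j\rangle\,dt\,,
\end{displaymath}
where the inner supremum is over the families of
Proposition~\ref{prop:trace}. We recall the theorem of Constantin,
Foias and Temam \cite{CFT}, \cite[Ch.~V, \S\S2--3]{Temam}, as it
applies here.
\begin{thm}
  \label{thm:CFT}
  The sum of the first $n$ uniform Lyapunov exponents on $\A_L$ is at
  most $q_n$. If $q_n<0$, then
  \begin{displaymath}
    \dim_H\A_L\leq n\quad\mathrm{and}\quad
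    \dim_F\A_L\leq n\max_{1\leq j\leq n}\Bigl(1+\frac{(q_j)_+}{|q_n|}\Bigr)\,.
  \end{displaymath}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
  By invariance, each $u_0\in\A_L$ lies in $S(L^{2/3})V$. Hence
  \eqref{eq:ext} holds for its orbit on $\T\times[0,T]$ as soon as
  $T\geq L^{2/3}$. With \eqref{eq:trace}, this gives a numerical
  constant $C_1>0$ such that
  \begin{displaymath}
    q_n\leq C_1L-\frac{n^5}{2L^4}\quad\mathrm{for\ all}\ n\geq1\,,
  \end{displaymath}
  which proves the statement on Lyapunov exponents. Take
  $n=\lceil(4C_1)^{1/5}L\rceil$. Then $q_n\leq-C_1L$, while
  $q_j\leq C_1L$ for all $j$. Theorem~\ref{thm:CFT} yields
  $\dim_F\A_L\leq2n\leq CL$.

  For the lower bound, the operator $\mathcal L_0$ has discrete
  spectrum on $V$, with eigenvalues $\xi^2-\xi^4$ for non zero
  $\xi\in(2\pi/L)\Z$. The number $n_+$ of positive ones, counted with
  multiplicity, is at least $L/\pi-2$. By the (strong) unstable
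  manifold theorem \cite[Ch.~5]{Babin-Vishik}, there is a $C^1$
  manifold of dimension $n_+$ through $0$ whose points have backward
  orbits converging to $0$. These points lie on bounded complete
  orbits, hence in $\A_L$, and so $\dim_H\A_L\geq n_+$.
\end{proof}

\end{document}
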